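\documentclass[12pt]{article}
\usepackage{a4,amsthm,amsmath,amssymb,cite}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand\JJ{{\mathbb J}}
\newcommand\RR{{\mathbb R}}
\newcommand\XX{{\mathcal X}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{The four-vertex profile of tournaments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Linial and Morgenstern asked which combinations of densities of the four $4$-vertex tournaments can occur in large tournaments. We determine this three-dimensional region. The main part of its boundary is governed by random blow-ups of transitive tournaments whose part sizes form a geometric progression, satisfy an explicit three-term recurrence, or are all equal except for one. We also describe the structure of all tournament limits on this part of the boundary. The proof compares an arbitrary tournament with a random blow-up by means of a quadrature rule for its score distribution, and it uses no computer assistance.
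\end{abstract}

\section{Introduction}

Many problems in extremal graph theory ask which combinations of subgraph densities can occur in a large graph. Erd\H os, Lov\'asz and Spencer~\cite{ELS} determined the dimension of the region formed by the densities of the $k$-vertex graphs, but its shape is understood only through a few projections. The best known one is the region of edge and triangle densities, whose description was completed by Razborov~\cite{Raz} and extended to larger cliques by Nikiforov~\cite{Nik} and Reiher~\cite{Rei}. Already for $k=3$, the results for general graphs concern two-dimensional projections of a three-dimensional region~\cite{HLNPS,GGHHKV}.

For tournaments, the first non-trivial case is $k=4$, and the region is again three-dimensional. Linial and Morgenstern~\cite{LM15,LM16} initiated its study and asked for a full description. Their conjecture on cycles of length three and four, studied by Chan, Grzesik, Kr\'al' and Noel~\cite{CGKN}, concerns one projection of the region, and the inducibility problem for $4$-vertex tournaments concerns its extent along the coordinate axes. In this paper, we determine the whole region.

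To state the result, we need some notation. The four tournaments on four vertices are the transitive one, the strongly connected one, a cyclic triangle with a source, and a cyclic triangle with a sink. Let $p_T$, $p_C$, $p_+$ and $p_-$ be the respective probabilities that four random vertices of a tournament induce them. These probabilities sum to one, so they are determined by
\[s=2p_C+p_++p_-,\qquad v=p_C+p_-\qquad\mbox{and}\qquad c=\tfrac83\,p_C\,.\]
We call $(s,v,c)$ the \emph{profile} of the tournament, and we write $\Pi$ for the set of all limits of profiles of tournaments whose orders tend to infinity. The coordinates $s$ and $c$ are the densities of cycles of length three and four, normalized to be one in a random tournament, and $v$ is the probability that four random vertices induce a tournament with no source. Reversing all arcs replaces $v$ with $s-v$, so it is enough to describe the part of $\Pi$ where $v\le s/2$.

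The extremal examples come from the following construction. Let $\XX$ be the set of all sequences $x=(x_1,x_2,\ldots)$ of non-negative reals with sum at most one. Given $x\in\XX$, take disjoint sets $V_1,V_2,\ldots$ containing the fractions $x_1,x_2,\ldots$ of the vertices. Orient the edges inside each $V_i$ randomly, and orient the edges from $V_j$ to $V_i$ whenever $j>i$. The remaining vertices induce a transitive tournament and dominate every $V_i$. The limit profile of this \emph{random blow-up} is
\begin{equation}\label{eq-x}
s(x)=\sum_i x_i^3,\qquad v(x)=\frac12\sum_i x_i^4+\sum_{i<j}x_ix_j^3,\qquad c(x)=\sum_i x_i^4\,.
\end{equation}
For $s\in[0,1]$ and $v\ge s^{4/3}/2$, define
\begin{equation}\label{eq-h}
h(s,v)=\min\{c(x)\;:\;x\in\XX,\ s(x)=s,\ v(x)\le v\}\,.
\end{equation}
Our main result (Theorem~\ref{thm-main}) is that \emph{a point $(s,v,c)$ with $v\le s/2$ belongs to $\Pi$ if and only if}
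\begin{equation}\label{eq-main}
0\le s\le 1,\qquad v\ge\tfrac12s^{4/3}\qquad\mbox{\emph{and}}\qquad h(s,v)\le c\le\tfrac83v\,.
\end{equation}

For fixed $s$, the lower boundary $c=h(s,v)$ has three regimes (Theorem~\ref{thm-regimes}). For small $v$, the optimal part sizes form a geometric progression, and the boundary is given by
\begin{equation}\label{eq-geo}
v=\frac{(1+q^3)(1-q^3)^{1/3}}{2(1-q^4)}\,s^{4/3}\qquad\mbox{and}\qquad c=\frac{(1-q^3)^{4/3}}{1-q^4}\,s^{4/3},
\end{equation}
where $q$ is the ratio of the progression. For large $v$, all parts but one have the same size and $h$ does not depend on $v$. In between, there are finitely many parts and their sizes satisfy a three-term recurrence. In this regime, the boundary is the lower envelope of explicit two-parameter families, one for each number of parts. Theorem~\ref{thm-structure} gives the structure of the extremal tournaments in all three regimes.

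The main step is a comparison theorem (Theorem~\ref{thm-compare}): for every tournament, there is a single random blow-up with the same $s$ in which neither $v$ nor $c$ is larger. Both $s$ and $v$ depend only on the distribution of scores, and integration against the score distribution of a random blow-up is a midpoint rule. We find a midpoint rule that agrees with the given score distribution on a space of piecewise quadratic functions. Piecewise linear interpolation then embeds the blow-up isometrically in the vertex space of the tournament, where the two adjacency matrices can be compared by H\"older's inequality.

We finish the introduction with an account of earlier work. Linial and Morgenstern proved several inequalities valid on $\Pi$ in~\cite{LM15}. In~\cite{LM16}, they found the maximum of $c$ for given $s$, and they conjectured that the minimum is attained by a random blow-up with all parts equal except for a smaller one. Chan, Grzesik, Kr\'al' and Noel~\cite{CGKN} proved this for $s\ge1/9$ and described the extremal tournaments for $s\ge1/4$. We use their expression of $c$ through the skew-symmetric part of the adjacency matrix, as well as their extremal family. The conjecture for all $s$ is the projection of our result along the $v$-axis.

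Burke, Lidick\'y, Pfender and Phillips~\cite{BLPP} determined the maximum of $p_+$ using extensive flag algebra computations. It is attained by a blow-up with geometrically decreasing parts, which was found by Bo\.zyk, Grzesik and Kielak~\cite{BGK} and independently by Burgher and Burke (see~\cite{BLPP}). This blow-up is one point of the surface~\eqref{eq-geo}, and Corollary~\ref{cor-ind} recovers the maximum without a computer. The dimension of the analogous region for every $k$ was found in~\cite{KLPS}, and longer cycles were studied in~\cite{GKLV,FH,MT}.

\section{Preliminaries}

We write $[n]$ for $\{1,\ldots,n\}$, $a_+$ for $\max\{a,0\}$, and $\JJ$ for the all-one square matrix. The Schatten $4$-norm of a real matrix $M$ is $\|M\|_4=(\Tr(M^TM)^2)^{1/4}$. If $M$ is skew-symmetric, then $\|M\|_4^4=\Tr M^4$.

\subsection{Tournament matrices and limits}

We follow the terminology of~\cite{CGKN}. A \emph{tournament limit} is a measurable function $W:[0,1]^2\to[0,1]$ with $W(a,b)+W(b,a)=1$, which we also view as an integral operator. A $W$-random tournament is obtained by sampling uniform points of $[0,1]$ and directing an arc from $a$ to $b$ with probability $W(a,b)$. The profile $(s(W),v(W),c(W))$ is defined using the $W$-random tournament on four vertices, and it is continuous in the $L_1$-norm. A \emph{tournament matrix} is a non-negative matrix $A$ with $A+A^T=\JJ$. We identify it with the corresponding step function with steps of equal measure.

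We use the following standard facts, see~\cite{CGKN,Lov}. The set $\Pi$ is compact and equals the set of profiles of tournament limits. For every tournament limit $W$, there is a sequence of tournament matrices in which the density of every oriented graph converges to its density in $W$.

The \emph{score} of $a\in[0,1]$ is $\delta(a)=\int W(a,b)\dd b$. The \emph{score distribution} $\nu_W$ is the distribution of $\delta(a)$ for uniform $a$. Every measurable set $X$ satisfies Landau's inequality~\cite{Lan}
\begin{equation}\label{eq-landau}
\int_X\delta(a)\dd a\ge\int_{X\times X}W=\frac{|X|^2}{2}\,,
\end{equation}
with equality if and only if $W$ vanishes almost everywhere on $X\times([0,1]\setminus X)$.

\begin{proposition}\label{prop-formulas}
The profile $(s,v,c)$ of a tournament limit $W$ satisfies
\[s=\Tr(2W)^3=4-12\int u^2\dd\nu_W,\qquad v=1-4\int u^3\dd\nu_W,\]
\[c=\Tr(2W)^4=\frac{4s-1}{3}+\Tr B^4,\]
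where $B$ is the operator with kernel $2W(a,b)-1$.
\end{proposition}

\begin{proof}
A tournament has at most one source, so a $W$-random tournament on $k$ vertices has a source with probability $k\int u^{k-1}\dd\nu_W$. The number $s$ is the expected number of cyclic triangles on four vertices, and a triangle is cyclic if and only if it has no source. This gives the first line.

The strongly connected $4$-vertex tournament has exactly one $4$-cycle, so $p_C=6\Tr W^4$. We expand $\Tr(2W)^4$ as in~\cite[Section 3]{CGKN}. Since $B$ is skew-symmetric, we get $1-4\int(2\delta-1)^2+\Tr B^4$. Finally, $\int(2\delta-1)^2=(1-s)/3$.
\end{proof}

For finite measures $\mu$ and $\mu'$ on $[0,1]$, we write $\mu\preceq\mu'$ if $\int f\dd\mu\le\int f\dd\mu'$ for every polynomial $f$ with $f'''\ge0$ on $[0,1]$. This forces equality for polynomials of degree at most two. Hence, $\nu_W\preceq\nu_{W'}$ implies that $s(W')=s(W)$ and $v(W')\le v(W)$. The next lemma is the classical sign rule for the error of Gauss--Radau quadrature.

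\begin{lemma}\label{lm-radau}
Let $0\le y<t\le1$. Suppose that $\mu$ is supported on $[0,t]$, that $\mu'$ is supported on $\{y,t\}$, and that the two measures have the same moments of order $0$, $1$ and $2$. Then $\mu\preceq\mu'$.
\end{lemma}

\begin{proof}
Suppose that $f'''\ge0$. Let $p$ be the polynomial of degree at most two with $p(y)=f(y)$, $p'(y)=f'(y)$ and $p(t)=f(t)$. For $u\in[0,t]$, we have $f(u)-p(u)=f'''(\zeta)(u-y)^2(u-t)/6\le0$ for some $\zeta\in[0,t]$. Thus $\int f\dd\mu\le\int p\dd\mu=\int p\dd\mu'=\int f\dd\mu'$.
\end{proof}

\subsection{Random blow-ups}

For $x\in\XX$, we always write
\[r_i=x_1+\cdots+x_i\qquad\mbox{and}\qquad y_i=\frac{r_{i-1}+r_i}{2}\,,\]
where $r_0=0$. Let $W_x(a,b)=1/2$ if $a$ and $b$ lie in the same interval $[r_{i-1},r_i)$, and let $W_x(a,b)=(1+\sgn(a-b))/2$ otherwise. A random tournament has $p_C=3/8$ and $p_-=1/8$, and a quarter of its triangles are cyclic. It follows that the profile of $W_x$ is given by~\eqref{eq-x}. The score distribution $\nu_x$ of $W_x$ consists of atoms of mass $x_i$ at the points $y_i$ and of the Lebesgue measure on $[\sum_ix_i,1]$. We call $x$ \emph{finite} if it has finitely many non-zero terms.

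\begin{lemma}\label{lm-sort}
\begin{itemize}
\item[(i)] Sorting the non-zero terms of $x\in\XX$ in non-increasing order preserves $s(x)$ and $c(x)$ and does not increase $v(x)$. If $x$ is finite and $\bar x$ is the sorted sequence, then $\nu_x\preceq\nu_{\bar x}$.
\item[(ii)] The non-increasing sequences in $\XX$ form a compact set under pointwise convergence, and $x\mapsto W_x$ is $L_1$-continuous on this set.
\end{itemize}
\end{lemma}

\begin{proof}
Two terms $a<b$ contribute $ab^3$ to $\sum_{i<j}x_ix_j^3$ if $a$ comes first, and $a^3b$ otherwise. This gives the first claim. If $a$ immediately precedes $b$, then exchanging them replaces two atoms of $\nu_x$ by two atoms, the upper of which lies above both old ones. The moments of order at most two are preserved because $s$ is. So the second claim follows from Lemma~\ref{lm-radau}.

Compactness in (ii) is clear. A non-increasing sequence satisfies $x_i\le1/i$, so the squares $[r_{i-1},r_i)^2$ with $i>m$ have total measure at most $1/m$. This gives the continuity.
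\end{proof}

The sequence $(s^{1/3},0,\ldots)$ is feasible in~\eqref{eq-h}. By Lemma~\ref{lm-sort}, the minimum in~\eqref{eq-h} therefore exists and is attained by a non-increasing sequence.

\section{Comparison with random blow-ups}

In this section, we associate a random blow-up with every tournament matrix. The blow-up depends only on the score distribution, and we build it one part at a time, starting from the lowest scores.

For $r\in[0,1)$, call a finitely supported measure $\nu$ on $[0,1]$ \emph{$r$-admissible} if it has mass $1-r$ and
\[\int u\dd\nu(u)=\frac{1-r^2}{2},\qquad \int(t-u)_+\dd\nu(u)\le\frac{(t-r)_+^2}{2}\quad\mbox{for all }t\in[0,1].\]
The score distribution of a tournament matrix is $0$-admissible. Indeed, if $X=\{a:\delta(a)<t\}$, then~\eqref{eq-landau} gives $\int(t-\delta)_+\le t|X|-|X|^2/2\le t^2/2$.

\begin{lemma}\label{lm-step}
Let $\nu$ be an $r$-admissible measure with at least two atoms. There exist reals $x>0$ and $t\in[r+x,1]$ and an $(r+x)$-admissible measure $\nu'$ with the following properties.
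\begin{itemize}
\item The measure $\nu'$ has fewer atoms than $\nu$, its smallest atom is at $t$, and it agrees with $\nu$ on $(t,1]$.
\item The point $y=r+x/2$ is not below the smallest atom of $\nu$.
\item Every polynomial $f$ of degree at most two satisfies
\[\int_{[0,t]}f\dd\nu=xf(y)+\nu'(\{t\})f(t)\,.\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $u_0<u_1$ be the two smallest atoms of $\nu$. For $t\in[u_1,1]$, set
\[P(t)=\int(t-u)_+\dd\nu,\quad Q(t)=\int(t-u)_+^2\dd\nu,\quad \xi(t)=\frac{P(t)^2}{Q(t)},\quad \eta(t)=t-\frac{Q(t)}{P(t)}\,.\]
These functions are continuous. Also $\eta(t)\ge u_0$, because $Q(t)\le(t-u_0)P(t)$.

At $t=u_1$, we have $\xi=\nu(\{u_0\})$ and $\eta=u_0$. Admissibility at the point $r+\xi$ gives $\xi(r+\xi-u_0)\le\xi^2/2$, that is, $\eta-r-\xi/2\ge0$. At $t=1$, we have $P=(1-r)^2/2$ and $\eta=1-P/\xi$, so
\[\eta-r-\frac{\xi}{2}=-\frac{(1-r-\xi)^2}{2\xi}\le0\,.\]
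Hence, there is $t\in[u_1,1]$ with $\eta(t)=r+\xi(t)/2$. Let $x=\xi(t)$ and $y=\eta(t)$.

The function $t-u$ takes different values at $u_0$ and $u_1$, so the Cauchy--Schwarz inequality gives $x<\nu([0,t])$. Let $\nu'$ consist of the restriction of $\nu$ to $(t,1]$ and an atom of mass $\nu([0,t])-x$ at $t$. The first two properties are now clear. The third holds for $1$, $t-u$ and $(t-u)^2$, and hence in general. It implies that $\nu'$ has the mass and the first moment required of an $(r+x)$-admissible measure. For $t'\in[t,1]$, it also implies that
\[\int(t'-u)_+\dd\nu'=\int(t'-u)_+\dd\nu-x(t'-y)\le\frac{(t'-r)^2}{2}-x(t'-y)=\frac{(t'-r-x)^2}{2}\,.\]
If $r+x>t$, then the choice $t'=r+x$ contradicts $\nu'(\{t\})>0$. So $t\ge r+x$. The integral on the left vanishes for $t'<t$, and thus $\nu'$ is $(r+x)$-admissible.
\end{proof}

\begin{lemma}\label{lm-quad}
Let $\nu$ be a $0$-admissible measure with at least two atoms. There exist a sequence $x=(x_1,\ldots,x_n)$ of $n\ge2$ positive reals with sum one and reals $0=t_0<\cdots<t_{n-1}=y_n$ such that $\nu$ is supported on $[0,y_n]$, $\nu\preceq\nu_x$,
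\begin{equation}\label{eq-knots}
0\le y_j-t_{j-1}\le\frac{x_j}{2}\le t_j-y_j\qquad\mbox{for all }j\in[n-1],
\end{equation}
and
\begin{equation}\label{eq-quad}
\int f\dd\nu=\sum_{i=1}^nx_if(y_i)
\end{equation}
for every function $f$ on $[0,y_n]$ that is a polynomial of degree at most two on each of the closed intervals $I_j=[t_{j-1},t_j]$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lm-step} repeatedly, starting with $\nu$, and let $x_j$ and $t_j$ be the reals obtained in the $j$-th step. After some number $n-1$ of steps, we reach an $r_{n-1}$-admissible measure with a single atom. This atom has mass $x_n=1-r_{n-1}$ and lies at $t_{n-1}=(1+r_{n-1})/2=y_n$. Lemma~\ref{lm-step} gives $r_j\le t_j\le y_{j+1}$ for $0\le j<n$, which implies~\eqref{eq-knots}.

The $j$-th step replaces a measure supported on $I_j$ by atoms at $y_j,t_j\in I_j$ and preserves the moments of order at most two. This yields~\eqref{eq-quad}, and Lemma~\ref{lm-radau} yields $\nu\preceq\nu_x$.
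\end{proof}

Fix $x$ and $t_0,\ldots,t_{n-1}$ as in Lemma~\ref{lm-quad}. A \emph{spline} is a function on $[0,y_n]$ that is affine on each $I_j$. A spline is determined on $I_j$ by its values at $y_j$ and $t_j$. Proceeding downwards from $t_{n-1}=y_n$, we see that there is a unique spline with any prescribed values at $y_1,\ldots,y_n$. Moreover, its restriction to $[t_{j-1},y_n]$ depends only on the values at $y_j,\ldots,y_n$.

Let $Z_k$ be the spline with $Z_k(y_i)=\sgn(i-k)$ for all $i\in[n]$, and let $Z=(Z_1,\ldots,Z_n)$. We have
\begin{equation}\label{eq-sumZ}
\sum_{k=1}^n x_kZ_k(a)=2a-1\,,
\end{equation}
since both sides are splines that agree at every $y_i$. Define a skew-symmetric bilinear form on $\RR^n$ by
\[\omega(f,g)=\sum_{k,l=1}^nx_kx_l\sgn(k-l)f_kg_l\,,\]
and set
\[\Gamma(a,b)=\omega(Z(a),Z(b)),\qquad H(a)=\int_0^a\omega(Z'(\tau),Z(\tau))\dd\tau,\]
\[S(a,b)=H(a)-H(b)-\Gamma(a,b)\,.\]
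The integrand defining $H$ is constant in the interior of each $I_j$, so $H$ is a spline. The functions $\Gamma$ and $S$ are skew-symmetric and are splines in each variable. The next lemma is the key to the comparison.

\begin{lemma}\label{lm-sign}
We have $S(a,b)\ge0$ whenever $a\ge b$, and $S(a,b)=0$ whenever $a$ and $b$ lie in the same interval $I_j$. In particular, $|S|$ is a spline in each variable.
\end{lemma}

\begin{proof}
Observe that
\[S(a,b)=\int_b^a\omega\bigl(Z'(\tau),Z(\tau)-Z(b)\bigr)\dd\tau\,.\]
Fix $j\in[n-1]$, and let $\sigma\in\RR^n$ be the derivative of $Z$ on $I_j$. For $\tau$ in the interior of $I_j$, the vector $Z(\tau)-Z(y_j)$ is a multiple of $\sigma$, so the integrand equals
\[G(b)=\omega\bigl(\sigma,Z(y_j)-Z(b)\bigr)\,.\]
The spline $G$ vanishes on $I_j$. It remains to show that $G\ge0$ on $[0,t_{j-1}]$ when $j\ge2$.

For $k<n$, the spline $Z_k$ equals one on $[t_k,y_n]$. Hence $\sigma_k=0$ for $k<j$, and $\sigma_j=1/(t_j-y_j)\le2/x_j$ by~\eqref{eq-knots}. In addition, $\sum_kx_k\sigma_k=2$ by~\eqref{eq-sumZ}. Writing $e_1,\ldots,e_n$ for the standard basis, we get
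\[\omega(\sigma,e_l)=2x_l\quad\mbox{for }l<j,\qquad\mbox{and}\qquad\omega(\sigma,e_j)=x_j(2-x_j\sigma_j)\ge0\,.\]
Since $Z(y_{i+1})-Z(y_i)=e_i+e_{i+1}$, it follows that $G(y_{j-1})>0$ and that
\[G(y_i)-G(y_{i+1})=2(x_i+x_{i+1})=4(y_{i+1}-y_i)\qquad\mbox{for }i\le j-2.\]
On $I_{j-1}$, the function $G$ is affine, vanishes at the right end and is positive at $y_{j-1}$. So it is non-negative on $I_{j-1}$.

The spline $E(b)=G(b)-G(y_{j-1})-4(y_{j-1}-b)$ vanishes at $y_1,\ldots,y_{j-1}$. By~\eqref{eq-knots}, for each $i<j$ there is $\rho_i\in[0,1]$ with $E(t_{i-1})=-\rho_iE(t_i)$. Thus, for $2\le i<j$, the value $E(t_{i-2})$ lies between $E(y_i)=0$ and $E(t_i)$. This shows that
\[E(I_1)\subseteq E(I_2)\subseteq\cdots\subseteq E(I_{j-1})\,.\]
So for every $b\le t_{j-2}$, there is $b'\in I_{j-1}$ with $E(b')=E(b)$, and then $G(b)=G(b')+4(b'-b)\ge0$.
\end{proof}

We can now prove the comparison theorem.

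\begin{theorem}\label{thm-compare}
For every tournament matrix $A$, there is a finite sequence $x\in\XX$ with sum one such that $\nu_A\preceq\nu_x$ and $c(x)\le c(A)$. In particular, $s(x)=s(A)$ and $v(x)\le v(A)$.
\end{theorem}

\begin{proof}
Let $N$ be the order of $A$, let $\delta_1,\ldots,\delta_N$ be its scores, and let $\nu=\nu_A$. The matrix $B=(2A-\JJ)/N$ is skew-symmetric, its entries have absolute value at most $1/N$, and its $a$-th row sums to $2\delta_a-1$. If $\nu$ has a single atom, then all scores are $1/2$ and we take $x=(1)$, because $c(A)=1+\Tr B^4\ge1$.

Otherwise, take $x$ from Lemma~\ref{lm-quad}. Let $D$ be the matrix of order $n$ with $D_{ij}=\sqrt{x_ix_j}\sgn(i-j)$. By Proposition~\ref{prop-formulas},
\begin{equation}\label{eq-diff}
c(A)-c(x)=\Tr B^4-\Tr D^4\,.
\end{equation}
Let $\varphi_i$ be the spline that is one at $y_i$ and zero at the other points $y_k$, and let $U$ be the $N\times n$ matrix with $U_{ai}=\varphi_i(\delta_a)/\sqrt{Nx_i}$. Applying~\eqref{eq-quad} to $\varphi_i\varphi_j$ shows that the columns of $U$ are orthonormal. So $\tilde B=UDU^T$ satisfies $\|\tilde B\|_4=\|D\|_4$ and $\tilde B^3=UD^3U^T$.

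By the definition of $\Gamma$, we have $(D^3)_{ij}=-\sqrt{x_ix_j}\,\Gamma(y_i,y_j)$. Since $\Gamma$ is a spline in each variable, it follows that $(\tilde B^3)_{ab}=-\Gamma(\delta_a,\delta_b)/N$. Therefore,
\begin{align*}
\Tr\tilde B^3B&=\frac1N\sum_{a,b=1}^N\bigl(H(\delta_a)-H(\delta_b)-S(\delta_a,\delta_b)\bigr)B_{ab}\\
&\ge2\int H(u)(2u-1)\dd\nu(u)-\iint|S(u,u')|\dd\nu(u)\dd\nu(u')\,.
\end{align*}
By Lemma~\ref{lm-sign}, both integrals can be evaluated using~\eqref{eq-quad}, and $|S(y_i,y_j)|=S(y_i,y_j)\sgn(i-j)$. As $2y_i-1=\sum_jx_j\sgn(i-j)$, we obtain
\begin{equation}\label{eq-key}
\Tr\tilde B^3B\ge\sum_{i,j=1}^nx_ix_j\Gamma(y_i,y_j)\sgn(i-j)=\Tr D^4=\|\tilde B\|_4^4\,.
\end{equation}
H\"older's inequality for Schatten norms gives $\Tr\tilde B^3B\le\|\tilde B\|_4^3\|B\|_4$. Hence $\|B\|_4\ge\|\tilde B\|_4=\|D\|_4$, and the theorem follows from~\eqref{eq-diff}.
\end{proof}

\begin{corollary}\label{cor-compare}
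For every tournament limit $W$, there is a non-increasing sequence $x\in\XX$ such that $\nu_W\preceq\nu_x$ and $c(x)\le c(W)$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm-compare} to tournament matrices converging to $W$, sort the resulting sequences, and pass to a pointwise convergent subsequence. The moments of a score distribution are densities of out-stars, so they converge. The claim now follows from Lemma~\ref{lm-sort}.
\end{proof}

\section{Feasible region}

Corollary~\ref{cor-compare} provides the lower bound on $c$ in~\eqref{eq-main}. To complete the description of $\Pi$, we need an inequality for sequences and two interpolation lemmas. For $q\in[0,1)$, let
\[\kappa(q)=\frac{(1+q)^3}{1-q^3}\qquad\mbox{and}\qquad\mu(q)=\frac{(1-q^3)^{1/3}}{1-q}\,.\]
Summing geometric series shows that the profile of a geometric progression with ratio $q$ satisfies~\eqref{eq-geo}, and that the sum of the progression is $\mu(q)s^{1/3}$.

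\begin{lemma}\label{lm-geo}
For every $q\in[0,1)$ and $x\in\XX$,
\[\kappa(q)c(x)+4v(x)\ge3\mu(q)s(x)^{4/3},\]
and equality holds for geometric progressions with ratio $q$.
\end{lemma}

\begin{proof}
The statement on equality follows from~\eqref{eq-geo}. By continuity, we may assume that $q>0$ and that $x$ is finite, and we use induction on the length of $x$. Write $\kappa=\kappa(q)$, $\mu=\mu(q)$, $a=x_1$ and $b^3=\sum_{i\ge2}x_i^3$. By the induction hypothesis, it is enough to show that
\[(\kappa+2)a^4+4ab^3+3\mu b^4\ge3\mu(a^3+b^3)^{4/3}.\]
By homogeneity, we can set $a^3=u$ and $b^3=1-u$. So we must show that
\[f(u)=(\kappa-2)u^{4/3}+4u^{1/3}+3\mu\bigl((1-u)^{4/3}-1\bigr)\]
is non-negative on $[0,1]$. With $z=(1/u-1)^{1/3}$, we have
\[\tfrac34u^{-1/3}f'(u)=z^3-3\mu z+\kappa-1\,.\]
Substitution shows that $f(0)=f(u_0)=f'(u_0)=0$ for $u_0=1-q^3$. By Rolle's theorem, $f'(u_1)=0$ for some $u_1\in(0,u_0)$. The cubic above is strictly convex for $z>0$, so $f'$ is negative on $(u_1,u_0)$ and positive on $(0,u_1)$ and on $(u_0,1)$. Hence $f\ge0$.
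\end{proof}

The first interpolation lemma changes only the coordinate $v$. It uses the extremal family found in~\cite{CGKN} to exchange consecutive parts continuously.

\begin{lemma}\label{lm-horizontal}
If $x\in\XX$ and $v$ lies between $v(x)$ and $s(x)-v(x)$, then $(s(x),v,c(x))\in\Pi$.
\end{lemma}

\begin{proof}
Truncating $x$ and appending many small terms changes $W_x$ arbitrarily little in $L_1$. Since $\Pi$ is closed, we may assume that $x$ consists of finitely many positive terms with sum one.

Consider two consecutive parts of measures $a$ and $b$. Split their union instead into a lower part of measure $a'$ and an upper part of measure $b'=a+b-a'$, where $a'$ moves from $a$ to $b$. Keep the value $1/2$ inside each of the two parts, and use the value $(1+\varepsilon)/2$ from the upper part to the lower one, where $\varepsilon=\sqrt{ab/(a'b')}\le1$. If $W$ is the resulting limit, then the operator $2W$ is block triangular. Its modified $2\times2$ block has trace $a+b$ and determinant $a'b'\varepsilon^2=ab$. So the eigenvalues do not change, and neither do $s$ and $c$.

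This deformation exchanges the two parts. A series of such exchanges reverses $x$, and the reversed sequence has $v$-coordinate $s(x)-v(x)$. The lemma follows by continuity.
\end{proof}

The second lemma changes only $c$. Its analogue without the coordinate $v$ was proved in~\cite{LM16} using a different mixture of two tournaments.

\begin{lemma}\label{lm-vertical}
If $(s,v,c_0)$ and $(s,v,c_1)$ belong to $\Pi$, then so does $(s,v,c)$ for every $c$ between $c_0$ and $c_1$.
\end{lemma}

\begin{proof}
Both points can be approximated by profiles of tournament matrices $A_0$ and $A_1$. After subdividing steps, we can assume that these have the same order $N$. As $\Pi$ is closed, it is enough to join $A_0$ to $A_1$ by a path of tournament limits whose score distributions are convex combinations of $\nu_{A_0}$ and $\nu_{A_1}$. Indeed, along such a path, $s$ and $v$ stay between their values at the ends.

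Let $L$ be the matrix of order $N$ with $L_{ij}=(1+\sgn(i-j))/2$, and let $\ell$ be its vector of scores. By~\eqref{eq-landau}, the score vector of $A_k$ is majorized by $\ell$. By the Hardy--Littlewood--P\'olya theorem, it equals $P_k\ell$ for a doubly stochastic matrix $P_k$. Then $P_kLP_k^T$ is a tournament matrix with the same scores as $A_k$, and we join the two matrices by a segment.

It remains to join $P_0LP_0^T$ to $P_1LP_1^T$. For $\lambda\in[0,1]$, consider the step function given by the tournament matrix
\[\begin{bmatrix}P_0LP_0^T&P_0LP_1^T\\P_1LP_0^T&P_1LP_1^T\end{bmatrix},\]
where the first $N$ steps have measure $(1-\lambda)/N$ and the others have measure $\lambda/N$. The scores of the steps are the entries of $P_0\ell$ and $P_1\ell$. So the score distribution is $(1-\lambda)\nu_{A_0}+\lambda\nu_{A_1}$.
\end{proof}

\begin{theorem}\label{thm-main}
A point $(s,v,c)$ with $v\le s/2$ belongs to $\Pi$ if and only if
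\[0\le s\le 1,\qquad v\ge\tfrac12s^{4/3}\qquad\mbox{and}\qquad h(s,v)\le c\le\tfrac83v\,.\]
A point $(s,v,c)$ with $v>s/2$ belongs to $\Pi$ if and only if $(s,s-v,c)$ does.
\end{theorem}

\begin{proof}
The second statement follows by reversing arcs. Suppose that $(s,v,c)\in\Pi$. Corollary~\ref{cor-compare} gives $x\in\XX$ with $s(x)=s$, $v(x)\le v$ and $c(x)\le c$. In particular, $s\in[0,1]$. Lemma~\ref{lm-geo} with $q=0$ gives $c(x)+4v(x)\ge3s^{4/3}$. Since $c(x)\le s^{4/3}$, we get $v\ge s^{4/3}/2$. Finally, $c\ge c(x)\ge h(s,v)$ and $v-3c/8=p_-\ge0$.

Conversely, suppose that $v\le s/2$ and that the three conditions hold. If $s=0$, then the point is $(0,0,0)$, which is the profile of transitive tournaments. So assume that $s>0$. An optimal sequence $x$ in~\eqref{eq-h} satisfies $v(x)\le v\le s-v(x)$. Hence $(s,v,h(s,v))\in\Pi$ by Lemma~\ref{lm-horizontal}. By Lemma~\ref{lm-vertical}, it remains to show that $(s,v,8v/3)\in\Pi$.

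Let $m=2v/s$, and note that $s^{1/3}\le m\le1$. For every $s'\in[0,1]$, there is a tournament limit with first coordinate $s'$ and $p_+=p_-=0$, and hence with $p_C=s'/2$, see~\cite[Observation 2.1 and its proof]{LM16}. Place such a limit with $s'=s/m^3$ on a set of measure $m$. Let the rest be transitive and dominate this set. The resulting limit has first coordinate $m^3s'=s$, and it satisfies $p_-=0$ and $p_C=m^4s'/2=v$. So its profile is $(s,v,8v/3)$.
\end{proof}

Linial and Morgenstern~\cite{LM16} also asked whether sets of profiles of tournaments are simply connected. We obtain the answer for four vertices.

\begin{corollary}
The set $\Pi$ is contractible.
\end{corollary}

\begin{proof}
Increasing $c$ linearly to $\frac83\min\{v,s-v\}$ is a deformation retraction of $\Pi$ onto the graph of a continuous function. The domain of this function is the convex set given by $0\le s\le1$ and $s^{4/3}/2\le v\le s-s^{4/3}/2$.
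\end{proof}

The next corollary determines the maximum of $p_+$ for each $s\le0.63$. Its last assertion was first proved in~\cite{BLPP}.

\begin{corollary}\label{cor-ind}
Let $q=0.14358\ldots$ be the positive root of $5q^3+6q^2+6q=1$, and let $\mu=\mu(q)$. Every tournament limit satisfies $p_+\le s-\frac34\mu s^{4/3}$, and this is tight for every $s\le\mu^{-3}=0.6300\ldots$. In particular, the maximum of $p_+$ is $\mu^{-3}/4=0.1575\ldots$.
\end{corollary}

\begin{proof}
The choice of $q$ means that $\kappa(q)=3/2$. Since $p_+=s-v-3c/8$, the inequality follows from Corollary~\ref{cor-compare} and Lemma~\ref{lm-geo}. Geometric progressions with ratio $q$ attain equality, and they belong to $\XX$ as long as $\mu s^{1/3}\le1$. The bound is largest at $s=\mu^{-3}$.
\end{proof}

\section{Regimes of the lower boundary}

We next analyze the optimization problem~\eqref{eq-h}. For $z\in(0,1]$, consider the sequence that consists of $\lfloor z^{-1}\rfloor$ terms equal to $z$ followed by $1-\lfloor z^{-1}\rfloor z$. The sum of its cubes is a continuous increasing bijection of $(0,1]$ as a function of $z$. Let $x^*(s)$ be the sequence of this form whose sum of cubes is $s$. This is the sequence from the conjecture of Linial and Morgenstern.

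\begin{lemma}\label{lm-lagrange}
Let $s>0$, and let $x$ be a non-increasing optimal sequence in~\eqref{eq-h}. If $x\ne x^*(s)$, then $v(x)=v$ and one of the following holds.
\begin{itemize}
\item The sequence $x$ is a geometric progression, possibly with ratio zero.
\item The non-zero terms of $x$ are $x_1>\cdots>x_n$ with $n\ge2$, their sum is one, and there is $\theta\in(0,1)$ such that
\begin{equation}\label{eq-rec}
\frac{\theta x_{i-1}^3-x_i^3}{x_{i-1}^2-x_i^2}-\frac{\theta x_i^3-x_{i+1}^3}{x_i^2-x_{i+1}^2}=\frac32(1-\theta)x_i\qquad\mbox{for }1<i<n.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Let $m=\sum_ix_i$. We claim that there are $\lambda,\beta,\gamma\ge0$ and $\alpha\in\RR$, not all zero, such that
\begin{equation}\label{eq-FJ}
4\lambda x_i^3+\gamma\Bigl(2x_i^3+3x_i^2r_{i-1}+\sum_{k>i}x_k^3\Bigr)+\beta=3\alpha x_i^2\qquad\mbox{whenever }x_i>0,
\end{equation}
such that $\gamma=0$ if $v(x)<v$, and such that $\alpha\le\gamma m$ if $m<1$.

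To see this, vary finitely many positive terms of $x$ and apply the Lagrange multiplier rule in the form of Fritz John~\cite{MF}. This form allows the multiplier $\lambda$ of the objective to vanish and needs no regularity of the constraints. If $m<1$, include one more variable $\tau\ge0$, which represents a new part of measure $\tau^{1/3}$ placed above all the others. This is legitimate because sorting the parts does not increase $v$. The new part adds $\tau$ to $s$, $\tau^{4/3}$ to $c$ and $m\tau+\tau^{4/3}/2$ to $v$, so the condition at $\tau=0$ reads $\gamma m-\alpha\ge0$. If $x$ is infinite, normalize the multipliers obtained for the first $N$ terms and take a limit point as $N\to\infty$. This proves the claim.

Suppose first that $\gamma=0$. Then $\alpha>0$, since otherwise~\eqref{eq-FJ} forces all multipliers to vanish. Hence $m=1$. The positive terms of $x$ are roots of $4\lambda X^3-3\alpha X^2+\beta$, so they take at most two values. Assume that they take values $z>y$ and that $y$ occurs at least twice. Replace one term $z$ by $z-2b$, and replace two consecutive terms $y$ by $y+b+\varepsilon$ and $y+b-\varepsilon$. By the implicit function theorem, there is $b=y\varepsilon^2/(z^2-y^2)+O(\varepsilon^4)$ for which $s(x)$ is preserved. Then $v(x)$ changes by $-2y^3\varepsilon+O(\varepsilon^2)$, and $c(x)$ changes by
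\[-\frac{4y(z-y)(2z+y)}{z+y}\,\varepsilon^2+O(\varepsilon^4)\,.\]
For small $\varepsilon>0$, this contradicts optimality. It follows that $x=x^*(s)$.

We can now assume that $\gamma=1$, and so $v(x)=v$. A sequence with a single non-zero term is geometric, so we also assume that $x_2>0$. Set $K=4\lambda+2$, $R_i=\alpha-r_i$ and $M_i=\beta+\sum_{k>i}x_k^3$. Equation~\eqref{eq-FJ} can be written in either of the forms
\begin{equation}\label{eq-forms}
3R_i=(K-3)x_i+\frac{M_i}{x_i^2}\qquad\mbox{and}\qquad 3R_{i-1}=(K-1)x_i+\frac{M_{i-1}}{x_i^2}\,.
\end{equation}
If $x_{i+1}>0$, then comparing the two expressions for $3R_i$ gives
\begin{equation}\label{eq-consec}
(K-3)x_i+\frac{M_i}{x_i^2}=(K-1)x_{i+1}+\frac{M_i}{x_{i+1}^2}\,.
\end{equation}
As $x_{i+1}\le x_i$, this implies that $(K-3)x_i\ge(K-1)x_{i+1}$. So $K>3$ and $x_{i+1}<x_i$.

Suppose that $x$ has $n<\infty$ non-zero terms. By~\eqref{eq-forms}, $\alpha-m=R_n>0$, and so $m=1$. Eliminating $M_i$ from the two expressions for $3R_i$ yields
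\[3R_i=\frac{(K-3)x_i^3-(K-1)x_{i+1}^3}{x_i^2-x_{i+1}^2}\qquad\mbox{for }i\in[n-1].\]
Since $R_{i-1}-R_i=x_i$, we obtain~\eqref{eq-rec} with $\theta=(K-3)/(K-1)$.

Finally, suppose that $x$ is infinite, and let $z_i=M_i^{1/3}/x_i$. By~\eqref{eq-consec}, the convex function $a\mapsto(K-3)a+M_i/a^2$ is smaller at $x_{i+1}$ than at $x_i$. Its derivative at $x_i$ is thus positive, which means that $z_i$ lies in the bounded interval $J=\{z>0:2z^3<K-3\}$. Let
\[f_1(z)=\frac{K-3}{z}+z^2\qquad\mbox{and}\qquad f_2(z)=\frac{K+z^3}{(1+z^3)^{1/3}}\,.\]
By~\eqref{eq-forms}, $f_1(z_i)=3R_i/M_i^{1/3}=f_2(z_{i+1})$. On $J$, we have $f_1'<0$ and $f_2'(z)=z^4(1+z^3)^{-4/3}f_1'(z)$, where the factor $z^4(1+z^3)^{-4/3}$ is at most some $\rho<1$. Hence the numbers $d_i=|f_2(z_i)-f_2(z_{i+1})|$ satisfy
\[d_i\le\rho\,|f_1(z_i)-f_1(z_{i+1})|=\rho\,d_{i+1}\,.\]
They are bounded, so they all vanish, and all $z_i$ are equal to the same $z$. Then $z^3x_i^3=M_i=(1+z^3)x_{i+1}^3$, so $x$ is a geometric progression.
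\end{proof}

The first fraction in~\eqref{eq-rec} has the form
\[\frac{\theta a^3-b^3}{a^2-b^2}=\theta\Bigl(a+\frac{b^2}{a+b}\Bigr)-\frac{(1-\theta)b^3}{a^2-b^2}\,,\]
which increases from $-\infty$ to $\infty$ as $a$ runs through $(b,\infty)$. So~\eqref{eq-rec} determines $x_{i-1}$ from $x_i$ and $x_{i+1}$. Hence, for $n\ge2$ and $\theta,q\in(0,1)$, there is a unique sequence $x_1>\cdots>x_n>0$ with sum one and $x_n=qx_{n-1}$ that satisfies~\eqref{eq-rec}. We denote it by $x(n,\theta,q)$.

The function $\mu(q)$ increases from $1$ to $\infty$. So for $s\in(0,1]$, there is a unique geometric progression with sum one and sum of cubes $s$. Let $v_1(s)$ be its $v$-coordinate, and let $v_2(s)=v(x^*(s))$.

\begin{theorem}\label{thm-regimes}
Let $s\in(0,1]$ and $v\ge s^{4/3}/2$.
\begin{itemize}
\item[(i)] If $v\le v_1(s)$, then the first equation in~\eqref{eq-geo} has a unique solution $q\in[0,1)$, and $h(s,v)$ is the value of $c$ given by the second.
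\item[(ii)] If $v_1(s)<v<v_2(s)$, then $h(s,v)$ is the minimum of $c(x)$ over the sequences $x=x(n,\theta,q)$ with $s(x)=s$ and $v(x)=v$.
\item[(iii)] If $v\ge v_2(s)$, then $h(s,v)=c(x^*(s))$, and $x^*(s)$ is the only non-increasing optimal sequence.
\end{itemize}
\end{theorem}

\begin{proof}
The coefficient of $s^{4/3}$ in the first equation in~\eqref{eq-geo} equals $1/2$ at $q=0$. It is increasing, because its logarithmic derivative is
\[q^2\left(\frac{2-4q^3}{1-q^6}+\frac{4q}{1-q^4}\right)\ge q^2\,\frac{2-4q^3+4q}{1-q^6}>0\qquad\mbox{for }q\in(0,1).\]
The sum $\mu(q)s^{1/3}$ also increases with $q$. So $\XX$ contains a geometric progression $x$ with $s(x)=s$ and $v(x)=v$ if and only if $v\le v_1(s)$. Such a progression is optimal by Lemma~\ref{lm-geo}, which proves (i).

In (ii), there is no such progression and $x^*(s)$ is not feasible, so the claim follows from Lemma~\ref{lm-lagrange}. For (iii), apply Lemma~\ref{lm-lagrange} with $v=2$, a value that $v(x)$ never reaches. It shows that $x^*(s)$ is the unique non-increasing minimizer of $c(x)$ subject to $s(x)=s$ alone.
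\end{proof}

The optimality of $x^*(s)$ among finite sequences with sum one is due to Linial and Morgenstern~\cite[Lemma 2.7]{LM16}, and Ma and Tang~\cite{MT} extended it to infinite sequences and other exponents. Combining Theorem~\ref{thm-regimes}(iii) with Corollary~\ref{cor-compare} gives the statement conjectured in~\cite{LM16}.

\begin{corollary}
Every tournament limit $W$ with $s(W)>0$ satisfies $c(W)\ge c(x^*(s(W)))$.
\end{corollary}

\section{Extremal tournaments}

We now describe the tournament limits on the lower boundary. A \emph{chain} for $W$ is a partition of $[0,1]$ into at most countably many linearly ordered measurable sets such that $W=1$ almost everywhere on $Y\times X$ whenever $X$ precedes $Y$. Almost every cycle lies within one set of a chain, so cycle densities are additive over the sets.

Besides our previous results, we use three published ones.
\begin{itemize}
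\item The Clarkson--McCarthy inequality~\cite{McC}: $\|M+M'\|_4^4+\|M-M'\|_4^4\le8(\|M\|_4^4+\|M'\|_4^4)$.
\item Jentzsch's theorem~\cite[Chapter V]{Sch}: the spectral radius of the operator with a bounded, non-negative and irreducible kernel on a finite measure space is an algebraically simple eigenvalue. Here, irreducible means that the kernel does not vanish almost everywhere on $X\times X^c$ for any $X$ such that both $X$ and $X^c$ have positive measure.
\item The case of two parts~\cite[Corollary 6]{CGKN}: if $s(W)\ge1/4$ and $c(W)=c(x^*(s(W)))$, then $W(a,b)=1/2+f(a)-f(b)$ almost everywhere for some measurable $f:[0,1]\to[0,1/2]$.
\end{itemize}

\begin{theorem}\label{thm-structure}
Let $W$ be a tournament limit with profile $(s,v,h(s,v))$, where $s>0$ and $v\le s/2$. The following holds up to null sets.
\begin{itemize}
\item[(i)] If $v\le v_2(s)$, then $W$ is a random blow-up. That is, there are a non-increasing optimal sequence $x$ in~\eqref{eq-h} and a chain $X_1,X_2,\ldots,X_\infty$ such that $|X_i|=x_i$ and $W=1/2$ on $X_i\times X_i$ for $i<\infty$, and $X_\infty$ contains no cyclic triangles.
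\item[(ii)] If $v\ge v_2(s)$, let $z$ be the first term of $x^*(s)$ and let $y=1-\lfloor z^{-1}\rfloor z$. Then $W$ has a finite chain in which, with at most one exception, each set has measure $z$ and $W=1/2$ on it. The exceptional set has measure $y$ or $z+y$, and on it $W(a,b)=1/2+f(a)-f(b)$ for a function $f$ with values in $[0,1/2]$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $A_m$ be tournament matrices converging to $W$, and let $x^{(m)}$ be the sequences given by Theorem~\ref{thm-compare}. As in Corollary~\ref{cor-compare}, we may assume that their sorted versions converge to a sequence $x$ with $\nu_W\preceq\nu_x$ and $c(x)\le c(W)$. Then $x$ is optimal in~\eqref{eq-h} and $c(x)=c(W)$.

Suppose that $v\le v_2(s)$. Lemma~\ref{lm-lagrange} gives $v(x)=v$, also when $x=x^*(s)$. So $\nu_W$ and $\nu_x$ have the same third moment. Testing $\nu_W\preceq\nu_x$ on the polynomials $Cu^3\pm u^k$ with large $C$ shows that all moments agree, and thus $\nu_W=\nu_x$. For $x_i>0$, let $X_i$ be the set of points with score $y_i$, and let $X_\infty$ be the rest. Equality holds in~\eqref{eq-landau} for every $X_1\cup\cdots\cup X_i$, so these sets form a chain.

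The rescaled restriction $W_i$ of $W$ to $X_i$ has all scores equal to $1/2$. By Proposition~\ref{prop-formulas}, $s(W_i)=1$ and $c(W_i)\ge1$, with equality only if $W_i=1/2$. Since $s(W)=\sum x_i^3$ and $c(W)=\sum x_i^4$, additivity yields (i).

Now suppose that $v\ge v_2(s)$, so that $x=x^*(s)$. Consider the matrices $B$, $\tilde B$, $U$ and $D$ from the proof of Theorem~\ref{thm-compare} for $A=A_m$. If $x^{(m)}=(1)$, we take $D=0$, $\tilde B=0$ and a constant unit column $U$. By~\eqref{eq-key} and H\"older's inequality, $\|B+\tilde B\|_4\ge2\|\tilde B\|_4$. The Clarkson--McCarthy inequality and~\eqref{eq-diff} then give
\[\|B-\tilde B\|_4^4\le8\bigl(c(A_m)-c(x^{(m)})\bigr)\to0\,.\]
Let $w$ be the vector of square roots of the terms of $x^{(m)}$. Since the splines $\varphi_i$ sum to one, we have $\JJ/N+\tilde B=U(ww^T+D)U^T$, and $ww^T+D$ is triangular with diagonal $x^{(m)}$. On the other hand, $\JJ/N+B=2A_m/N$. Passing to the limit, we obtain $\Tr(2W)^k=\sum_ix_i^k$ for all $k\ge4$. Hence the non-zero eigenvalues of $2W$, with multiplicities, are the non-zero terms of $x^*(s)$.

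Consider any finite chain of sets of positive measure. The eigenvalues are distributed among the restrictions of $2W$ to its sets. For a set $Y$ of the chain, let $g_1,\ldots,g_l$ be a real orthonormal basis of the span of the generalized eigenfunctions of the restriction with non-zero eigenvalues. The sum of these eigenvalues is
\[\sum_j\langle2Wg_j,g_j\rangle=\sum_j\Bigl(\int_Yg_j\Bigr)^2\le|Y|\,.\]
The terms of $x^*(s)$ sum to one, so equality holds for every $Y$. In particular, each set carries an eigenvalue, and the number of sets is bounded.

Choose a chain with the largest number of sets. The restriction to each set is then irreducible. By Jentzsch's theorem, its multiset of non-zero eigenvalues is $\{z\}$, $\{y\}$ or $\{z,y\}$, and the measure of the set is their sum. With one eigenvalue, the rescaled restriction has $s=c=1$, so it equals $1/2$ by Proposition~\ref{prop-formulas}. With two eigenvalues, it has the same $s$ and $c$ as a random blow-up with two parts, and~\cite[Corollary 6]{CGKN} applies.
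\end{proof}

Part (ii) shows that the constructions given in~\cite[Section 5]{CGKN} account for all minimizers of $c$ with given $s>0$.

\section{Concluding remarks}

In the intermediate regime, Theorem~\ref{thm-regimes} identifies the surfaces that form the lower boundary, but it does not say which number of parts $n$ is optimal at a given point $(s,v)$. We have not determined the curves along which this number changes.

The blow-up in Theorem~\ref{thm-compare} controls more than the profile. As $\nu_A\preceq\nu_x$, for every $k$ the probability that $k$ random vertices contain a source is at least as large in $W_x$ as in $A$. It would be interesting to know whether the same blow-up also satisfies $\Tr W_x^\ell\le\Tr W_A^\ell$ for every $\ell\ge3$ with $\ell\not\equiv2\pmod4$, where $W_A$ is the step function of $A$. This would imply the conjecture of Ma and Tang~\cite{MT} on cycles of these lengths. Our argument does not give it, because it relies on the fact that, for fixed scores, the density of $4$-cycles is a constant plus a power of a norm.

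\end{document}
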